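\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\D}{\mathbb D}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\E}{\mathcal E}
\newcommand{\M}{\mathcal M}
\newcommand{\n}{\mathfrak n}
\newcommand{\ve}{\varepsilon}
\DeclareMathOperator{\cl}{cl}

\begin{document}

\title{Turk's head knots and branched covers bounding rational homology balls}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For $n$ prime to $6$, every prime power fold cyclic branched cover of the closure $K_n$ of $(\sigma_1\sigma_2^{-1})^n$ bounds a rational homology ball. We show that the knots $K_n$ with $n\geq 7$ are linearly independent elements of order two in the topological concordance group. This determines which three-strand Turk's head knots are slice. The obstruction comes from higher-order Alexander modules with coefficients in a Weyl algebra.
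\end{abstract}
\maketitle

\section{Introduction}

Write $\Sigma_q(K)$ for the $q$-fold cyclic cover of $S^3$ branched along a knot $K$, and $\mathcal Q$ for the set of prime powers. Taking branched covers defines a homomorphism
\[
\varphi\colon\mathcal C\to\prod_{q\in\mathcal Q}\Theta^3_\Q,\qquad [K]\mapsto([\Sigma_q(K)])_{q\in\mathcal Q},
\]
from the smooth concordance group to a product of rational homology cobordism groups. Its kernel measures how far these covers are from detecting sliceness.

Knots of the form $K\#-K^r$ always lie in $\ker\varphi$. Among them Kirk and Livingston \cite{KL2} found an element of order two, Kim and Livingston \cite{KimL} a subgroup $\Z^\infty$, and Livingston \cite{Liv} a subgroup $(\Z_2)^\infty$ built from satellites of $8_{17}$.

Aceto, Meier, A.~Miller, M.~Miller, Park and Stipsicz \cite{A+} found examples that make no use of reversal. Let $K_{m,n}$ be the Turk's head knot $Th(2m+1,n)$, so that $K_n:=K_{1,n}$ is the closure of $(\sigma_1\sigma_2^{-1})^n$. They showed that $[K_{m,n}]\in\ker\varphi$ for odd prime powers $n$. Their main theorem says that $K_7$, $K_{11}$, $K_{17}$, $K_{23}$ and $8_{17}\#8_{17}^r$ span a subgroup $(\Z_2)^5$. The non-sliceness of $K_7$ is due to Sartori \cite{Sar}. Interest in the sliceness of Turk's head knots goes back to Conway and Trotter, and $K_5$ is slice; see the survey \cite{DPS}. To our knowledge, only finitely many $K_n$ with $n$ odd were known not to be slice, each by a separate machine computation.

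We treat the whole family. First, the prime power hypothesis is unnecessary.

\begin{thm}\label{thm:main1}
Every strongly positive-amphichiral knot represents an element of $\ker\varphi$. In particular, $[K_{m,n}]\in\ker\varphi$ for every odd $n$ prime to $2m+1$.
\end{thm}

Our main result is the following.

\begin{thm}\label{thm:main2}
The knots $K_n$, where $n\geq7$ runs over all integers prime to $6$, form a basis of a subgroup $(\Z_2)^\infty\leq\ker\varphi$. This subgroup injects into the topological concordance group.
\end{thm}

For even $n$ the knot $K_n$ fails the Fox--Milnor condition, so we obtain a classification.

\begin{cor}
The knot $Th(3,n)$ is slice, smoothly or topologically, if and only if $n=1$ or $n=5$.
\end{cor}

Twisted Alexander polynomials \cite{KL1}, which were used in \cite{A+,Sar}, are hard to factor uniformly in $n$. We instead deform the abelian representation in nilpotent directions. Every root of $\Delta_{K_n}$ is double. We show that the deformation splits one of these roots at fourth order, and that separating its two branches requires a square root missing from the coefficient field. This violates the noncommutative Fox--Milnor condition that comes from the work of Cochran, Orr and Teichner \cite{COT}; see also \cite{Coc,CF}. The deformation need not extend over a slice disk exterior, and we get around this with a descent argument. All calculations are done by hand. The one outside computation we use is Sartori's theorem that $K_7$ is not slice, which holds topologically since it is proved with twisted Alexander polynomials.

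\begin{rem}
For $n\geq11$ we prove more. By Theorem~\ref{thm:non-slice} and the Fox--Milnor condition, the Alexander polynomial of any knot concordant to $K_n$ is divisible by the square of a polynomial $\Psi_n$ of degree $\phi(n)$, where $\phi$ is Euler's function. Thus for primes $p\geq11$ the concordance genus of $K_p$ equals its genus $p-1$. Since $\Psi_n$ has roots on the unit circle and the Alexander polynomials of the knots in \cite{Liv} do not, the span of the $K_n$ with $n\geq11$ meets Livingston's subgroup trivially. We do not address the sliceness of $K_{m,n}$ for $m\geq2$.
\end{rem}

Section~\ref{sec:balls} contains the proof of Theorem~\ref{thm:main1} and Section~\ref{sec:obs} that of Theorem~\ref{thm:main2}. The non-vanishing of two coefficients is established in Appendix~\ref{sec:app}.

\section{Branched covers bounding rational homology balls}\label{sec:balls}

In this section everything is smooth. The next lemma is a variation on a construction of Kawauchi \cite{Kaw}.

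\begin{lem}\label{lem:ball}
If a rational homology sphere $Y$ has an orientation-reversing involution $\iota$ with isolated fixed points, then $Y$ bounds a rational homology ball.
\end{lem}

\begin{proof}
The Lefschetz number of $\iota$ is $2$ and each fixed point has index $1$, so there are two fixed points. The quotient of $Y\times[-1,1]$ by $(\iota,-1)$ is oriented, has boundary $Y$, and has two singular points, both cones on $\mathbb{RP}^3$. Deleting the cones leaves a manifold with $b_1=b_2=0$. Since $\mathbb{RP}^3\cong-\mathbb{RP}^3$, we can glue the two new boundary components to obtain an oriented manifold with $b_1=b_3=1$ and $b_2=0$. Surgery on a circle generating its rational first homology gives a manifold with $b_1=b_3=0$ and Euler characteristic $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main1}]
Let $K$ be a non-trivial knot that is preserved, with its orientation, by an orientation-reversing involution of $S^3$. The fixed set is not a sphere, since $K$ would then lie in it or be reversed. So it consists of two points, which are not on $K$. A lift to $\Sigma_q(K)$ that fixes a preimage of one of them is an involution as in Lemma~\ref{lem:ball}. Finally, Long observed that $K_{m,n}$ is strongly positive-amphichiral for odd $n$; see \cite{Long,DPS}.
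\end{proof}

\section{Sliceness obstructions from higher-order Alexander modules}\label{sec:obs}

From now on $n$ is prime to $6$. Put $\tau(s)=s+s^{-1}$ and $\Delta(s,\lambda)=\tau(s)+\tau(\lambda)-1$. The reduced Burau matrix of $\sigma_1\sigma_2^{-1}$ has determinant $1$ and trace $1-\tau(t)$, so
\[
\Delta_{K_n}(t)\doteq\prod_{s^n=1,\ s\neq1}\Delta(s,t).
\]
Let $\Psi_n\in\Z[t]$ be the minimal polynomial of a root of $\Delta(e^{2\pi i/n},t)$. Most of this section is devoted to the following theorem.

\begin{thm}\label{thm:non-slice}
Let $n\geq11$, and let $J$ be a knot with $\Psi_n\nmid\Delta_J$. Then $K_n\#J$ is not topologically slice.
\end{thm}

We begin with the obstruction. Let $\K$ be a skew field with an automorphism $T$ and a commuting involution $*$. The ring $R=\K[t^{\pm1}]$, where $trt^{-1}=T(r)$ and $t^*=t^{-1}$, is a principal ideal domain. A finitely generated torsion right $R$-module is finite-dimensional over $\K$, so it has a class in the free abelian group on the simple modules. Taking the conjugate transpose of a square presentation matrix gives an exact duality $\M\mapsto\M^\dagger$. For a space or pair $Y$ with torsion twisted cohomology, put $\cl(Y)=\sum(-1)^i[H^i(Y;R)]$.

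If $N$ is a torsion-free nilpotent group with an automorphism $T$, we can take $\K$ to be the Ore field of $\Q N$, so that $N\rtimes\Z\subset R^\times$. By \cite[Section 2]{COT}, a finite free complex over $\Q[N\rtimes\Z]$ that becomes acyclic over $\Q$ has torsion homology over $R$.

\begin{prop}\label{prop:FM}
Let $W$ be the exterior of a locally flat slice disk and $M=\partial W$. Let $N=N_0\trianglelefteq N_1\trianglelefteq N_2$ be torsion-free nilpotent groups. Let $T$ be an automorphism of this chain with no non-trivial periodic element in $N_1/N_0$ or $N_2/N_1$. Suppose that $\pi_1W\to N_2\rtimes\Z$ lifts the abelianization and sends $\pi_1M$ into $N\rtimes\Z$. Then, over the ring $R$ associated with $N$, we have $\cl(M)=\mathbf c+\mathbf c^\dagger$ for some $\mathbf c$.
\end{prop}

\begin{proof}
Let $\K_i$ be the Ore field of $\Q N_i$. Since $W$ is acyclic relative to a meridian, its homology over $\K_2[t^{\pm1}]$ is torsion. Over this ring $H^i(W,M)\cong H_{4-i}(W)$ and $H^{i+1}(W)\cong H_i(W)^\dagger$, so $\cl(M)=\cl(W)+\cl(W)^\dagger$. Extension of scalars is exact and commutes with $\dagger$. It therefore suffices to show that extension from $\K_i$ to $\K_{i+1}$ takes distinct simple modules to distinct simple modules. This follows once we know that every submodule $L$ of an extended module $\M\otimes\K_{i+1}$ is extended; for distinctness, apply this to the graph of an isomorphism.

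Choose a $\K_i$-basis of $\M$. Clearing denominators, write $L$ as the column span of a matrix $\sum_bU_b\,b$ and as the kernel of a matrix $\sum_aa\,V_a$. Here $U_b,V_a$ have entries in $\K_i$, and $a,b$ run over finite sets of coset representatives for $N_{i+1}/N_i$. As $L=Lt^j$, it is also the column span of $\sum_bU_{j,b}\,T^{-j}(b)$ for some matrices $U_{j,b}$ over $\K_i$. Hence
\[
\sum_{a,b}a\,V_aU_{j,b}\,T^{-j}(b)=0.
\]
There are no non-trivial periodic elements, so for large $j$ the products $aT^{-j}(b)$ lie in distinct cosets. They are then linearly independent over $\K_i$, and all $V_aU_{j,b}$ vanish. Thus the columns of the $U_{j,b}$ lie in $L\cap\M$ and span $L$.
\end{proof}

\subsection{The roots of the Alexander polynomial}

For each pair $\{s,s^{-1}\}$ of non-trivial $n$th roots of unity choose a root $\lambda_s$ of $\Delta(s,t)$. It is an algebraic unit, and it is real or has modulus one. Let $F\subset\C$ be the field generated by all the $s$ and $\lambda_s$.

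\begin{lem}\label{lem:roots}
\begin{enumerate}
\item Each $\lambda_s$ is conjugate to $\lambda_s^{-1}$ and has both real and non-real conjugates. The $\lambda_s$ are multiplicatively independent.
\item If $s'\neq s^{\pm1}$ and one of $ss'$, $s/s'$ has prime order, then none of the four numbers $\lambda_s^{\pm1}\lambda_{s'}^{\pm1}-1$ is a unit.
\end{enumerate}
\end{lem}

\begin{proof}
Let $F_0$ be the real subfield of the $n$th cyclotomic field. Then $\lambda_s$ is quadratic over $F_0$ with discriminant $(\tau(s)+1)(\tau(s)-3)$. For $s=e^{2\pi ij/d}$ of order $d$, this is negative exactly when $j$ lies in $U=\{j\in\Z_d^\times:|j|<d/3\}$. Since $1\in U$ and $(d-1)/2\notin U$, the first sentence follows, and $\lambda_s$ is not a root of unity.

The set of $j$ with $j,2j,\dots,2^rj\in U$ is $\{j\in\Z_d^\times:|j|<d/(3\cdot2^r)\}$, which equals $\{\pm1\}$ for a suitable $r$. So only multiplication by $\pm1$ preserves $U$. Suppose that $F_0(\lambda_s)=F_0(\lambda_{s'})$. Then the two discriminants have the same sign in every embedding, so $\tau(s)$ and $\tau(s')$ have the same stabilizer in the Galois group. Thus $s$ and $s'$ have the same order, and $s'=s^j$ with $jU=U$. Hence $s'=s^{\pm1}$. It follows that the $\lambda_s$ are eigenvectors in $F^\times\otimes\Q$ for distinct characters of $\operatorname{Gal}(F/F_0)$, which proves (1).

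It also follows that the four numbers in (2) are conjugate. They are not units, because
\[
(\lambda_s\lambda_{s'}-1)(\lambda_s/\lambda_{s'}-1)=-\lambda_ss^{-1}(1-ss')(1-s/s').\qedhere
\]
\end{proof}

\subsection{Two recurrences}\label{sec:rec}

We now set up the algebra that will describe the twisted monodromy of $K_n$. Let $\A$ be the algebra over $\C[\hbar]$ generated by $Z_1,Z_2$ with $[Z_1,Z_2]=\hbar$. Symmetric ordering identifies its elements with their \emph{symbols}, which are polynomials in commuting variables $z_1,z_2$. The product becomes $ab+\frac\hbar2\{a,b\}+O(\hbar^2)$, and $[a,b]=\hbar\{a,b\}$ if $a$ is quadratic. We call the elements of $\Q+\Q Z_1+\Q Z_2$ \emph{affine}.

For a \emph{weight} $(s,\lambda)\in(\C^\times)^2$ put $P=s\lambda$ and $Q=\lambda/s$, so that $\lambda\Delta=(1+P)(1+Q)-\lambda$. On the smooth irreducible curve $\E=\{\Delta=0\}$ define
\[
f=s^2(s+\lambda^{-1})=\frac{s^2}{1+Q},\qquad \chi=(f,1),\qquad \Lambda=\frac{(1+P)^2}P=\frac Q{(1+Q)^2}.
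\]
Then
\begin{equation}\label{eq:f}
f(s,\lambda)f(s^{-1},\lambda^{-1})=\Lambda(s,\lambda)=\Lambda(s^{-1},\lambda)^{-1},\qquad f(s,\lambda)f(s,\lambda^{-1})=s^5.
\end{equation}

Take central variables $\xi_\ell$, each with a weight in $\E$ and an affine element $Y_\ell$. Weights of monomials are multiplicative. Let $S$ and $T$ multiply a monomial of weight $(s,\lambda)$ by $s$ and $\lambda$ respectively. With $\epsilon_m=(-1)^m$, our first recurrence is
\begin{equation}\label{eq:h}
h_{m+2}=T(h_m),\qquad h_{m+2}\,S^{\epsilon_m}(h_m)=S^{3\epsilon_m}(h_{m+1}).
\end{equation}
We solve it by $h_m=\exp u_m$, where $u=(u_0,u_1)$ is $\sum\xi_\ell Y_\ell\chi_\ell$ plus central quadratic terms. By the Baker--Campbell--Hausdorff formula, the condition on the coefficient $u_{ij}$ of $\xi_i\xi_j$ is
\begin{equation}\label{eq:quad}
\begin{pmatrix}1+Q&-s^2\\-\lambda s^{-2}&1+P\end{pmatrix}u_{ij}
=-\frac{[Y_i,Y_j]}2\begin{pmatrix}(Q_i-Q_j)f_if_j\\P_i-P_j\end{pmatrix}.
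\end{equation}
The matrix is evaluated at the weight of $\xi_i\xi_j$. Its determinant is $\lambda\Delta$, and on $\E$ its kernel is spanned by $\chi$. We take $u_{ij}=0$ when $[Y_i,Y_j]=0$.

By \eqref{eq:h}, the operators $k_m=h_mS^{\epsilon_m}$ satisfy $k_{m+2}=k_mk_{m-1}^{-1}k_m^{-1}$. Our second recurrence is
\begin{equation}\label{eq:c}
c_{m+2}=k_mc_{m-1}+(1-k_m)c_m,\qquad\text{that is,}\qquad d_{m+2}+d_{m+1}+k_md_m=0,
\end{equation}
where $d_m=c_m-c_{m-1}$. Let $\B(d_0,d_1)=(d_2,d_3)$. When $h_m=1$ and $S=s$, this is a matrix $\B_0(s)$ with characteristic polynomial $t\Delta(s,t)$.

Let $p$ be the least prime factor of $n$, let $s_0=e^{2\pi i/p}$, and let $(s_0,\lambda_0)\in\E$. Note that $|\lambda_0|=1$. The $\lambda_0$-eigenvectors of $\B_0(s_0^{\pm1})$ are
\[
\psi^+=(1,-s_0-\lambda_0),\qquad\psi^-=(-s_0-\lambda_0,\lambda_0).
\]

\begin{defn}
Let $\mathbf e$ be a symbol of weight $(s_0,\lambda_0)$, and let $\xi$ be a monomial such that $\xi\mathbf e$ has weight $(s_0^{\pm1},\lambda_0)$. Work modulo the monomials that do not divide $\xi$. Suppose that $\Delta\neq0$ wherever \eqref{eq:quad} has to be solved, and at the weight of $\xi'\mathbf e$ for each divisor $\xi'\neq1,\xi$. We can then solve
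\[
(\B-T)d=\lambda_0\,\psi^\pm\,\mathfrak o\,\xi\mathbf e,\qquad d=\psi^+\mathbf e+\text{higher terms},
\]
degree by degree. The element $\mathfrak o\in\A$ is unique, and we call it the \emph{obstruction} of $\xi$.
\end{defn}

Two cases matter. Let $\alpha_0(s,\lambda)$ be the obstruction of a product of two variables of weights $(s,\lambda)$ and $(s^{-1},\lambda^{-1})$, both with $Y=1$, and put
\[
\alpha(s,\lambda)=\alpha_0(s,\lambda)+\Lambda(s,\lambda)\,\alpha_0(s^{-1},\lambda).
\]
When $s_0s_1s_2=1$, let $\beta(s_1,s_2)$ be the obstruction of $x_1y_1x_2y_2$, where $x_i$ and $y_i$ have weights $(s_i,\lambda_i)$ and $(s_i,\lambda_i^{-1})$ in $\E$ and both have $Y=Z_i$. By homogeneity its symbol has the form
\begin{equation}\label{eq:symbol}
\kappa_0z_1^2z_2^2+\kappa_1\hbar z_1z_2+\kappa_2\hbar^2,\qquad\kappa_i\in\C.
\end{equation}
The following is proved in Appendix~\ref{sec:app}.

\begin{prop}\label{prop:choice}
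For $n\geq11$ there are points $(s_i,\lambda_i)\in\E$, $i=1,2,3$, with the following properties.
\begin{enumerate}
\item The $s_i$ are primitive $n$th roots of unity, $s_0s_1s_2=1$, and $s_0^{\pm1},\dots,s_3^{\pm1}$ are distinct. For $1\leq i<j\leq3$, one of $s_is_j^{\pm1}$ has order $p$.
\item $\alpha(s_i,\lambda_i)\neq0$ for $i=1,2,3$.
\item $\beta(s_1,s_2)\neq0$, while $\beta(s,s')=0$ whenever $s\in\{s_1^{\pm1},s_2^{\pm1}\}$, $s'=s_3^{\pm1}$ and $s_0ss'=1$.
\item $\lambda_0\lambda_1\lambda_2$ is not a square in $F$.
\end{enumerate}
\end{prop}

\subsection{A nilpotent representation}\label{sec:rep}

Fix such points. Suppose that $K_n\#J$ is as in Theorem~\ref{thm:non-slice} and has a slice disk with exterior $W$. Then $M=\partial W$ is the union along a torus of the exteriors $X$ of $K_n$ and $X_J$ of $J$. A subscript $\infty$ denotes the infinite cyclic cover.

For the rest of this section we take $\A$ to be defined over $F$. Let $\D$ and $\D(\theta)$ be the skew fields of fractions of $\A$ and $\A[\theta_1^{\pm1},\theta_2^{\pm1},\theta_3^{\pm1}]$, and put
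\[
\widehat\K=\D(\theta)((\ve)),\qquad\widehat R=\widehat\K[t^{\pm1}].
\]
The variables $\theta_i,\ve$ are central in $\widehat\K$. The automorphism $T$ fixes $\D$ and $\ve$, and $T\theta_i=\lambda_i\theta_i$. The involution conjugates $F$, fixes $Z_1,Z_2$, and negates $\hbar,\ve$. It fixes $\theta_i$ if $\lambda_i$ is real and inverts it otherwise. Expanding in iterated Laurent series in the $\theta_i$ and using Lemma~\ref{lem:roots}, we see that for $r\in\D(\theta)$ and a scalar $\mu$,
\begin{equation}\label{eq:T}
Tr-r\in\D\ \Rightarrow\ r\in\D,\qquad Tr=\mu r\neq0\ \Rightarrow\ \mu\in\langle\lambda_1,\lambda_2,\lambda_3\rangle.
\end{equation}
The same holds with $\C$ in place of $F$.

The image of $H_1(M_\infty;\Q)$ in $H_1(W_\infty;\Q)$ has order $g(t)$ with $g(t)g(t^{-1})\doteq\Delta_{K_n\#J}$. As $\Psi_n$ is irreducible and symmetric, it divides $g$. So there are non-zero maps $x_i\colon H_1(M_\infty;\Q)\to\Q(\lambda_i)$ that factor through this image and satisfy $x_i(tv)=\lambda_ix_i(v)$. Let $y_i$ be $x_i$ followed by the automorphism $\lambda_i\mapsto\lambda_i^{-1}$. These maps vanish on the Alexander module of $J$.

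Let $Y_1,Y_2,Y_3$ be affine elements, to be chosen later. Let $\n_1$ and $\n_2$ be the rational vector spaces of elements $r=-r^*$ in
\[
\sum_iF\,\ve Y_i\theta_i^{\pm1}\qquad\text{and}\qquad\sum_{i<j}F\,\ve^2\hbar\,\theta_i^{\pm1}\theta_j^{\pm1}
\]
respectively, where the sums include all signs. Then $N=\exp(\n_1\oplus\n_2)$ is a $T$-invariant torsion-free nilpotent group of unitary elements of $\widehat\K$. Their symbols are exponentials of distinct polynomials divisible by $\ve$, so they are linearly independent. Thus $\Q N$ and its Ore field embed in $\widehat\K$, compatibly with $T$ and $*$.

\begin{lem}\label{lem:rep}
There is a lift $\pi_1M\to N\rtimes\Z$ of the abelianization whose reduction modulo $\exp\n_2$ is given on $H_1(M_\infty)$ by $\sum_i\ve Y_i(\theta_ix_i+\theta_i^{-1}y_i)$. On $X_J$ it is conjugate to the abelianization. Over $\widehat R$ we have $\cl(M)=\mathbf c+\mathbf c^\dagger$ for some $\mathbf c$.
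\end{lem}

\begin{proof}
For $j>0$ the module $H_j(W_\infty;\Z)$ is finitely generated and $t-1$ acts on it surjectively. So it is annihilated by an element of $1+(t-1)\Z[t^{\pm1}]$. Consequently, if an algebraic unit $\mu$ is an eigenvalue of $t$ on $H_j(W_\infty;\C)$, then $\mu-1$ is a unit. The same holds for $H_1(M_\infty;\C)$. By Lemma~\ref{lem:roots}(2), no eigenvalue of $T$ on $\n_2$ occurs in these modules.

Adjoin a central variable $z$ with $Tz=z+1$, and put $N_1=\exp(\n_1\oplus\n_2[z])$ and $N_2=\exp(\n_1[z]\oplus\n_2[z])$. The $\Q[t^{\pm1}]$-modules $\n_i[z]$ are divisible, hence injective. No eigenvalue of $T$ on them is a root of unity. The map in the statement therefore extends to $H_1(W_\infty)\to\n_1[z]$, and this defines $\pi_1W\to\n_1[z]\rtimes\Z$. The obstruction to lifting to $N_2\rtimes\Z$ lies in
\[
H^2(W;\n_2[z])=\operatorname{Hom}_{\Q[t^{\pm1}]}(H_2(W_\infty;\Q),\n_2[z])=0.
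\]
After conjugation the lift sends $\pi_1M$ into $N_1\rtimes\Z$. Since $H^1(M;\n_2[z]/\n_2)=0$, a further conjugation moves the image into $N\rtimes\Z$. The claim about $X_J$ holds because $H^1(X_J;\n_i)=0$ for $i=1,2$. Now apply Proposition~\ref{prop:FM} and extend scalars to $\widehat R$.
\end{proof}

\subsection{The twisted monodromy of $K_n$}

Let $A$ be the closure of $\sigma_1\sigma_2^{-1}$ and $B$ its axis. The components of $A\cup B$ can be interchanged \cite[Section 2]{A+}. So $X$ is the $n$-fold cyclic cover of the solid torus $S^3\smallsetminus\nu B$ branched along $A$. It fibers over the circle, and the fiber $\Sigma$ is the cyclic cover of a disk branched at three points. Let $\widetilde A\subset X$ be the preimage of $A$.

The group of $A\cup B$ is the semidirect product of the free group on meridians $g_{-1},g_0,g_1$ of $A$ with the cyclic group on a meridian $b$ of $B$. Successive crossings act by
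\[
(g_0,g_{-1},g_1)\mapsto(g_2,g_0,g_1)\mapsto(g_2,g_1,g_3)\mapsto\cdots,
\]
where $g_{m+2}=g_m^{\epsilon_m}g_{m-1}g_m^{-\epsilon_m}=bg_mb^{-1}$. Every triple has the same product, namely the boundary of the disk.

Induce the representation of Lemma~\ref{lem:rep} to this group. It acts on the functions $\Z_n\to\widehat R$. Writing $S$ for the cyclic shift, $g_m^{\epsilon_m}$ acts as $k_m=h_mS^{\epsilon_m}$ for some $h_m\colon\Z_n\to N$. Since $T-1$ is invertible on $\n_1$ and $\n_2$, we may conjugate so that $b$ acts as $t$. The boundary word commutes with $b$, so it acts as $S^3$. This says that $k_{m+2}k_m=S^{3\epsilon_m}k_{m+1}$. Thus the $h_m$ satisfy \eqref{eq:h}.

Let $e_i$ be the function $j\mapsto s_i^j$. By \eqref{eq:h}, the coefficients of $\ve Y_i\theta_i$ and $\ve Y_i\theta_i^{-1}$ in $u=(\log h_0,\log h_1)$ have the form
\[
\sum_\pm x_i^\pm e_i^{\pm1}\chi(s_i^{\pm1},\lambda_i)\qquad\text{and}\qquad\sum_\pm y_i^\pm e_i^{\pm1}\chi(s_i^{\pm1},\lambda_i^{-1}),\qquad x_i^\pm,y_i^\pm\in F.
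\]
Under Shapiro's lemma these are the decompositions of $x_i,y_i\in H^1(\Sigma;F)$ into eigenvectors of the deck group. In particular $x_i^\pm,y_i^\pm$ do not depend on the $Y_i$. The quadratic part of $u$ is determined by \eqref{eq:quad}, so $h$ is a specialization of the solution in Subsection~\ref{sec:rec}.

Both recurrences are preserved by the operation $\rho$ that replaces $m$ by $m+1$ and composes functions with $j\mapsto-j$. It satisfies
\begin{equation}\label{eq:rho}
\rho\bigl(e_i^{\pm1}\chi(s_i^{\pm1},\lambda)\bigr)=\lambda f(s_i^{\pm1},\lambda)\,e_i^{\mp1}\chi(s_i^{\mp1},\lambda).
\end{equation}

\begin{lem}\label{lem:lag}
The numbers $x_i^\pm,y_i^\pm$ are non-zero, and $x_i^-y_i^+=\Lambda(s_i,\lambda_i)\,x_i^+y_i^-$.
\end{lem}

\begin{proof}
The classes $x_i,y_i$ are defined over $\Q(\lambda_i)$. This field has a real embedding, so it does not contain $s_i$. Hence neither class is an eigenvector of the deck group, which is the first claim.

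Cap off $\Sigma$ with a Seifert surface for $J$. The resulting class in $H_2(W_\infty;\Q)$ is $t$-invariant and therefore zero. As $x_i,y_i$ extend over $W_\infty$, their intersection pairing on $\Sigma$ vanishes. This pairing is non-singular and invariant under the deck group. It is negated by $\rho$, because $\rho$ is induced by $g_m\mapsto g_{m+1}^{-1}$, which inverts the boundary word. By \eqref{eq:rho} and \eqref{eq:f}, the coefficient of $x_i^+y_i^-$ in the pairing is thus $-\Lambda$ times that of $x_i^-y_i^+$. Both are non-zero and there are no other terms.
\end{proof}

The cohomology of the punctured disk relative to its three inner boundary circles is concentrated in degree one. A class is an affine action of the free group, with the given linear part, together with fixed points $c_{-1},c_0,c_1$ of the generators, up to translation. The resulting fixed points $c_m$ of the $g_m$ satisfy \eqref{eq:c}. By excision, Shapiro's lemma and the Wang sequence, the only cohomology of $(X,\widetilde A)$ is therefore
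\[
H^2(X,\widetilde A;\widehat R)=\operatorname{coker}\bigl(t-\B\colon\widehat R^{2n}\to\widehat R^{2n}\bigr).
\]

Modulo $\ve$ we have $\B=\B_0:=\bigoplus_{s^n=1}\B_0(s)$. By Lemma~\ref{lem:roots}, the only eigenvalue of $\B_0$ in $\lambda_0\langle\lambda_1,\lambda_2,\lambda_3\rangle$ is $\lambda_0$, with eigenvectors $e_0^{\pm1}\psi^\pm$. So $\B_0-\lambda_0T$ is diagonalizable on $\A[\theta^{\pm1}]^{2n}$, and its kernel is the $\A$-span of these two vectors. By induction on the power of $\ve$, there are a unique $2n\times2$ matrix $d$ and a unique $C\in M_2(\ve\A[[\ve]])$ such that
\[
\B d=\lambda_0T(d)(1+C),\qquad d\equiv(e_0\psi^+,e_0^{-1}\psi^-)\pmod\ve,
\]
and the higher terms of $d$ have no component in this kernel. Since $(t-\B)d=T(d)(t-\lambda_0(1+C))$, the module
\[
\M_0=\operatorname{coker}\bigl(t-\lambda_0(1+C)\bigr)
\]
is a two-dimensional submodule of $H^2(X,\widetilde A;\widehat R)$.

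\begin{prop}\label{prop:simple}
The elements $Y_1,Y_2,Y_3$ can be chosen so that $\M_0$ is simple.
\end{prop}

\begin{proof}
\emph{The form of $C$.} Regard $C$ as a power series in $\xi=(x_i^\pm,y_i^\pm)$, and index its rows and columns by $\pm$. Since $C$ does not involve $\theta$, each of its monomials is a product of factors $x_i^\pm y_i^\pm$, with any combination of signs. The first coordinate of the weight of the monomial is $1$ on the diagonal, and $s_0^{-2}$ in $C_{-+}$. The operation $\rho$ sends $e_0\psi^+$ to $e_0^{-1}\psi^-$, and the latter to $\lambda_0e_0\psi^+$. By uniqueness,
\[
C_{--}(\xi)=C_{++}(\rho\xi),\qquad C_{+-}(\xi)=\lambda_0C_{-+}(\rho\xi).
\]
Diagonal monomials of degree at most four are products of factors $x_i^+y_i^-$ and $x_i^-y_i^+$. By \eqref{eq:rho}, \eqref{eq:f} and Lemma~\ref{lem:lag}, these factors take the same values at $\xi$ and $\rho\xi$. So both diagonal entries are $\ve^2H+\ve^4H'+O(\ve^6)$, where $H'\in\A$ and
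\[
H=\sum_ia_iY_i^2,\qquad a_i=x_i^+y_i^-\alpha(s_i,\lambda_i)\neq0.
\]
The entry $C_{-+}$ has no quadratic terms. Its quartic terms correspond to relations $s_0s_i^{\pm1}s_j^{\pm1}=1$ with $1\leq i\leq j\leq3$. A relation with $i=j$ contributes a scalar multiple of $Y_i^4$.

Assume for now that all such scalars vanish. By Proposition~\ref{prop:choice}(3), with $Y_1=Z_1$, $Y_2=Z_2$ and $\beta=\beta(s_1,s_2)$, we have
\[
C_{-+}=\ve^4\mu_+\beta+O(\ve^6),\qquad C_{+-}=\ve^4\mu_-\beta+O(\ve^6),
\]
where $\mu_+=x_1^+y_1^+x_2^+y_2^+$ and $\mu_-=\lambda_0(s_1s_2)^{-5}x_1^-y_1^-x_2^-y_2^-$. Roots of unity of odd order are squares. So Lemma~\ref{lem:lag} shows that $x_i^+y_i^+x_i^-y_i^-\equiv\Lambda(s_i,\lambda_i)\equiv\lambda_i$ modulo squares in $F$. Hence $\mu_+/\mu_-\equiv\lambda_0\lambda_1\lambda_2$ is not a square.

Take $Y_3=1+j(Z_1+Z_2)$, with $j\in\{1,2\}$ chosen so that $a_1a_2+j^2a_3(a_1+a_2)\neq0$. Then the symbol of $H$ has a non-degenerate critical point. There $a_1z_1=a_2z_2=-ja_3(1+jz_1+jz_2)$, which forces $z_1z_2\neq0$. By \eqref{eq:symbol}, the symbol of $\beta$ is non-zero at this point. The symbol of every commutator with $H$ vanishes there, so $\beta\notin[H,\A]$, even over $\C(\hbar)$.

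\emph{There is no invariant line.} A proper non-zero submodule of $\M_0$ gives a non-zero $v\in\widehat\K^2$ with $(1+C)v\in T(v)\widehat\K$. Exchanging the coordinates if necessary, we may take $v=(1,r)$ with $r=\sum_{i\geq0}r_i\ve^i$. Then
\[
T(r)(1+C_{++}+C_{+-}r)=C_{-+}+(1+C_{--})r.
\]
By induction and \eqref{eq:T}, every $r_i$ lies in $\D$. The coefficients of $\ve^2$ and $\ve^4$ now give
\begin{equation}\label{eq:riccati}
[H,r_0]=0,\qquad[H,r_2]+[H',r_0]+\mu_+\beta-\mu_-r_0\beta r_0=0.
\end{equation}
Over $\C$, write $H=aa'+\text{const}$, where $a,a'$ have degree one and $[a,a']\neq0$. Then $[H,a]$ is a non-zero multiple of $\hbar a$, and $\D$ embeds in the skew Laurent series field $\C(\hbar,H)((a))$. The first equation says that $r_0\in\C(\hbar,H)$. The coefficient of $a^0$ in the second says that $(\mu_+-\mu_-r_0^2)\beta_0=0$, where $\beta_0$ is the coefficient of $a^0$ in $\beta$. We have $\beta_0\neq0$, since $\beta-\beta_0$ is the commutator of $H$ with a polynomial in $a,a'$. So $r_0=\pm\sqrt{\mu_+/\mu_-}$. But a scalar that is a quotient of two elements of $\A$ lies in $F$, a contradiction.

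Finally, suppose that a relation with $i=j$ contributes a non-zero multiple of $Y_i^4$. Take $Y_i=1$ and the other two elements zero. Then \eqref{eq:riccati} holds with scalars $H$, $H'$ and $\beta\neq0$, and with $\mu_+/\mu_-\equiv\lambda_0$ modulo squares. This is impossible by Lemma~\ref{lem:square}.
\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:non-slice}]
Suppose that $K_n\#J$ is slice, and choose the representation so that $\M_0$ is simple. In a class $\mathbf c+\mathbf c^\dagger$, the members of the set $\{\M_0,\M_0^\dagger\}$ have even total multiplicity. We contradict Lemma~\ref{lem:rep} by showing that their total multiplicity in $\cl(M)$ is one.

Suppose that a module is presented by $t-U$, where $U$ has entries in $\D(\theta)[[\ve]]$ and reduces modulo $\ve$ to an invertible matrix over $F$. Call the eigenvalues of that matrix the \emph{exponents} of the presentation. If two such modules share a composition factor, then some ratio of an exponent of one to an exponent of the other lies in $\langle\lambda_1,\lambda_2,\lambda_3\rangle$. Indeed, the factor inherits two $t$-invariant $\D(\theta)[[\ve]]$-lattices. After scaling by a power of $\ve$, the first lies in the second but not in $\ve$ times the second. This gives a non-zero map between subquotients of the two reductions. After extending $F$ to $\C$, the reductions have one-dimensional composition factors given by the exponents, and \eqref{eq:T} applies.

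Both $\M_0$ and $\M_0^\dagger$ have exponents $\lambda_0,\lambda_0$, since $|\lambda_0|=1$. Now
\[
\cl(M)=\cl(X,\widetilde A)+\cl(\widetilde A)+\cl(X_J)-\cl(\partial X_J).
\]
The exponents of $H^2(X,\widetilde A)/\M_0$ are the remaining eigenvalues of $\B_0$. The holonomy of $\widetilde A$ lies in $Nt^{\pm3}$, so its exponents are cube roots of unity. None of these lies in $\lambda_0\langle\lambda_1,\lambda_2,\lambda_3\rangle$. The last two terms are combinations of modules $\widehat R/g\widehat R$ with $g\in F[t]$ irreducible. Such a module is one-dimensional or has no exponent in $F$. So nothing other than $\M_0$ itself contributes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main2}]
The knots $K_n$ lie in $\ker\varphi$ by Theorem~\ref{thm:main1}. They are negative-amphichiral \cite{A+}, so they have order at most two. Consider a non-empty sum of distinct members of the family, and write it as $K_n\#J$ with $n$ the largest index. The product formula for the Alexander polynomials shows that $\Psi_n\nmid\Delta_J$. If $n\geq11$, the sum is not topologically slice by Theorem~\ref{thm:non-slice}. Otherwise the sum is $K_7$, which is not topologically slice by \cite{Sar}.
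\end{proof}

\appendix
\section{Computation of the obstructions}\label{sec:app}

Here we prove Proposition~\ref{prop:choice}. We first evaluate $\alpha$ and $\kappa_1$ at some $p$th roots of unity by reducing modulo $p$. This settles the case of prime $n$. For composite $n$ we then bound the number of zeros of $\alpha$ and $\kappa_1$.

\begin{lem}\label{lem:modp}
We have $\alpha(s_0^l,\lambda)\neq0$ whenever $p\nmid l$. We have $\kappa_1\neq0$ at $(s_1,s_2)=(s_0,s_0^{-2})$, and also at $(s_0^2,s_0^{-3})$ if $p\geq11$.
\end{lem}

\begin{proof}
Work in the integers of $\overline{\Q}_p$ and put $\pi=s_0-1$. Let $\omega$ be the cube root of unity with $\lambda_0\equiv\omega^2$, and put $\gamma=\omega-\omega^2$. The points of $\E$ over $s_0^k$ are $(s_0^k,\lambda^{\pm1})$, where
\[
\lambda=\omega^2(1-\gamma\pi^2k^2/3)+O(\pi^3).
\]
We use the letter $x$ for variables whose weight has second coordinate $\equiv\omega^2$, and $y$ for the others. Rescale them by $-\pi\omega$ and $-\pi\omega^2$ respectively. Let $D$ multiply a monomial of weight $(s_0^k,\,\cdot\,)$ by $k$. Then
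\[
k_m=1+\epsilon_m\pi X_m+O(\pi^2),\qquad X_m=D+\omega^m\Phi+\omega^{-m}\Phi'.
\]
For $\alpha_0$ we have $\Phi=x$ and $\Phi'=y$. For $\beta(s_0^a,s_0^b)$, where $a+b=-1$, put $\mathsf N=1+a^2+b^2$ and $\nu=(b-a)/\mathsf N$. Then
\[
\Phi=x_1Z_1+x_2Z_2+\hbar\nu\,y_1y_2,\qquad\Phi'=y_1Z_1+y_2Z_2+\hbar\nu\,x_1x_2.
\]
This follows from \eqref{eq:quad}. For $x_1x_2$ we have $\Delta=\pi^2\mathsf N+O(\pi^3)$ and $Q_1-Q_2\equiv P_2-P_1\equiv\omega^2\pi(b-a)$ modulo $\pi^2$, and similarly for $y_1y_2$. For $x_iy_j$ we have $\Delta\equiv3$, so that term is $O(\pi^2)$.

Let $\hat k_m$ be the affine map with linear part $k_m$ and fixed point $c_m$. By \eqref{eq:c}, $c_{m+6}=\hat k_{m+2}\hat k_{m+1}^{-1}\hat k_{m+2}^{-1}\hat k_{m+1}(c_m)$, so
\[
c_{m+6}-c_m=\pi^2\bigl(X_{m+2}X_{m+1}(c_m-c_{m+1})-X_{m+1}X_{m+2}(c_m-c_{m+2})\bigr)+O(\pi^3).
\]
Modulo $\pi$ and constant sequences we have $c_m=\omega^mv+\omega^{-m}w$. In the coordinates $(v,w)$, six steps of the recurrence therefore act as $1-\gamma\pi^2\mathcal L+O(\pi^3)$, where
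\[
\mathcal L=\begin{pmatrix}
D^2-2\Phi\Phi'+\Phi'\Phi&2D\Phi'-\Phi'D-\Phi^2\\
\Phi D-2D\Phi+\Phi'^2&-D^2+2\Phi'\Phi-\Phi\Phi'
\end{pmatrix}.
\]
On $\xi\mathbf e$ the operator $T^3$ is $1-\gamma\pi^2E+O(\pi^3)$, where $E=1+\sum_xk^2-\sum_yk^2$ and the sums run over the variables in $\xi$.

Decompose each coefficient of $d$ into eigenvectors of $\B_0$. Modulo $\pi$ this is the decomposition into $v$ and $w$. A component whose eigenvalue is not congruent to that of $T$ is $O(\pi)$, by the equation $\B d=Td$. The other components are found from the six-step equation, which reduces to $Ed=\mathcal Ld$. By induction they are integral as long as the relevant numbers $E\mp D^2$ are units. Up to a fixed non-zero factor, the obstruction then reduces to the $v$-component of $(\mathcal L-E)d$ in the top degree.

For $\alpha_0(s_0^l,\lambda)$ we find $w_x=-(1+2l)/(2+2l+2l^2)$, and the obstruction reduces to
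\[
(1-l)w_x-1=-\frac{3(1+l)}{2(1+l+l^2)}.
\]
Since $\Lambda\equiv1$, the number $\alpha$ reduces to the sum of this expression over $\pm l$, which is $-3/(1+l^2+l^4)\neq0$. If $p$ divides $1+l+l^2$, then $1+2l$, $1-l$ and $1-l+l^2$ are units. In that case exactly one of the two summands is non-integral, so again $\alpha\neq0$. The same applies with $-l$ in place of $l$. Inverting $\lambda$ only divides $\alpha$ by $\Lambda$.

For $\beta$, put $\eta=\hbar/(2z_1z_2)$ and work modulo $\eta^2$. The product of the elements with symbols $z_1^iz_2^j$ and $z_1^{i'}z_2^{j'}$ is the commutative product times $1+(ij'-ji')\eta$. Suppressing the powers of $z_1,z_2$, the equations are
\begin{align*}
w_{x_1}&=\nu,& 4ab\,v_{x_1y_1}&=(2a-b)\nu-1,\\
ab\,w_{y_1y_2}&=1+\nu\eta,& -2a\,v_{x_1y_2}&=b\nu(1-\eta)-1-3\eta,
\end{align*}
\[
\mathsf N\,w_{x_1y_1x_2}=(1-2\eta)v_{x_1y_1}-2a(1+\eta)v_{x_2y_1}+4\nu\eta,
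\]
together with their images under the symmetry $1\leftrightarrow2$, $a\leftrightarrow b$, $\nu\mapsto-\nu$, $\eta\mapsto-\eta$. The obstruction reduces to $\Omega+\Omega'-(2+4\nu\eta)w_{y_1y_2}$, where
\[
\Omega=(a+2b)(1-2\eta)w_{x_1y_1x_2}-(1-4\eta)v_{x_1y_1}-(1+3\eta)v_{x_2y_1}
\]
and $\Omega'$ is its image under the symmetry. The values are as follows.
\[
\renewcommand{\arraystretch}{1.2}
\begin{array}{c|c|c}
(a,b)&(1,-2)&(2,-3)\\\hline
\mathsf N,\ \nu&6,\ -1/2&14,\ -5/14\\
v_{x_1y_1},\ v_{x_2y_2}&3/8,\ 7/16&7/48,\ 9/56\\
v_{x_1y_2}&2\eta&(-1+57\eta)/56\\
v_{x_2y_1}&(-1+7\eta)/8&(-1+13\eta)/21\\
w_{y_1y_2}&(-2+\eta)/4&(-14+5\eta)/84\\
w_{x_1y_1x_2}&(5-34\eta)/48&(113-1346\eta)/4704\\
w_{x_2y_2x_1}&(7+110\eta)/96&(3+286\eta)/784\\\hline
\text{obstruction}&-3\eta/2&-25\eta/98
\end{array}
\]
For the stated primes, every division is by a unit and the final coefficient of $\eta$ is a unit.
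\end{proof}

\begin{lem}\label{lem:degree}
The rational function $\alpha$ has at most $20$ zeros on $\E$. The coefficient $\kappa_1$ of $\beta(s_1,(s_0s_1)^{-1})$ vanishes for at most $16$ of the values $s_1\in\C^\times$ at which it is defined.
\end{lem}

\begin{proof}
Neither function vanishes identically, by Lemma~\ref{lem:modp}. Put $\tilde d=(Sd_0,S^{-1}d_1)$. Up to an invertible constant matrix, $(\B-T)d$ equals
\begin{equation}\label{eq:chain}
\begin{pmatrix}1+Q&s\\Q&1+P\end{pmatrix}\tilde d+\begin{pmatrix}(h_0-1)\tilde d_0\\(h_1-1)\tilde d_1\end{pmatrix},
\end{equation}
where the matrix is evaluated at the weight of each monomial. So the obstruction of $\xi$ is a sum over increasing chains of divisors of $\xi$. Each step multiplies componentwise by a coefficient of $h-1$, and each intermediate divisor contributes the inverse of the matrix. For $\alpha$ the resulting denominators are the four functions $\Delta(s_0s^{\pm1},\lambda_0\lambda^{\pm1})$. For $\beta$ they are as follows, where $\{i,j\}=\{1,2\}$:
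\[
\begin{array}{lll}
\text{(i)}&\text{divisors of degree }1\text{ or }3&\tau(\lambda_0\lambda_i^{\pm1})-\tau(\lambda_j),\\
\text{(ii)}&\text{the divisors }x_iy_i&-(s_1-s_1^{-1})(s_2-s_2^{-1}),\\
\text{(iii)}&\text{other divisors of degree }2&\tau(\lambda_0\lambda_1^{\pm1}\lambda_2^{\pm1})+1,\\
\text{(iv)}&\text{quadratic terms of }u&\tau(\lambda_1\lambda_2^{\pm1})-\tau(\lambda_0).
\end{array}
\]

\emph{Growth at infinity.} The curve $\E$ has four ends. At each of them $s^{\pm1}$ is a local parameter and $\lambda\sim-s^{\pm1}$. One of $P,Q$ tends to $-1$, and the other has a double zero or pole. Give a vector of weight $(s,\lambda)$ the norm $\max(|v_0||Q||P|^{-1/2},|v_1|)$, which is submultiplicative under componentwise products. On $\E$,
\[
|f||Q||P|^{-1/2}=|P|^{1/2}/|1+Q|=|1+P|/|Q|^{1/2}.
\]
So $\chi$ and $(Qf,P)$ have norm $O(1+|P|)$ at all four ends. In this norm the off-diagonal entries of the matrices in \eqref{eq:quad} and \eqref{eq:chain} have sizes $|P|^{1/2}$ and $|Q|^{1/2}$. Their inverses therefore have norm
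\[
O\bigl((|s|+|s|^{-1}+|\lambda|+|\lambda|^{-1})/|\Delta|\bigr).
\]
This is bounded at the ends for every denominator listed above, because a cancellation of leading terms would force $\lambda_0$ to be a root of unity. Hence the coefficients of both obstructions are $O(\prod_\ell(1+|P_\ell|))$, the product being over the variables involved.

It follows that $\alpha$ has at most double poles at the two ends where $P\to0,\infty$, and is bounded at the other two. Each of its four denominators has simple poles at the four ends, hence four zeros. So $\alpha$ has at most $20$ poles, and at most $20$ zeros.

The function $\kappa_1$ is invariant under $\lambda_i\mapsto\lambda_i^{-1}$ for $i=1,2$, so it is rational in $s_1$. As $s_1$ tends to $\infty$ or $0$, exactly one $P_\ell$ is unbounded, so $\kappa_1=O(|s_1|^{\pm2})$.

\emph{Finite poles of $\kappa_1$.} Let $\Pi$ be the product of the four factors $1-\lambda_0\lambda_1^{\pm1}\lambda_2^{\pm1}$. It is a Laurent polynomial in $s_1$ with exponents in $[-2,2]$. Up to a monomial, a denominator of type (i) or (iv) is a product of two of these factors. A chain contributing to $\kappa_1$ has at most three such denominators. If it has three, then their pairs of factors consist of two with the same first sign, two with the same second sign, and two with both signs opposite. No factor lies in all three pairs, so the product divides $\Pi^2$. A chain also has at most one denominator of type (ii) or (iii). We claim that
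\[
\kappa_1\,\Pi^2\,(s_1-s_1^{-1})(s_2-s_2^{-1})
\]
has no pole in $\C^\times$. It is then a Laurent polynomial with exponents in $[-8,8]$, which proves the lemma.

Only type (iii) needs attention. At $s_i=1$ we have $d\lambda_i=0$ and $d\lambda_j\neq0$, so such a denominator has at most a simple zero, which is cancelled. Suppose then that $s_1,s_2\neq1$, and let $\xi'$ be a divisor of type (iii). Work modulo the monomials not dividing $\xi/\xi'$. There is a unique $G_m=1+\cdots$ with $k_mG_m=G_m$, and finding it requires division only by $1-s_1$, $1-s_2$ and $1-s_0$. By uniqueness, $G_{m+2}=k_mG_{m-1}=T(G_m)$. So $c_m=\omega^{\pm m}G_m$ solves \eqref{eq:c}, and its differences $d^\pm$ satisfy $\B d^\pm=\omega^{\pm2}T(d^\pm)$. Since $S$ fixes $\xi'\mathbf e$, the vectors $T(d^\pm)\xi'\mathbf e$ lie in the image of $\B-T$ for generic $s_1$. Their lowest coefficients are a constant basis of $\C^2$. We may therefore cancel the error in degree $\xi'$ by subtracting multiples of these vectors. This computes the same obstruction with no denominator of type (iii), and the bounds on the other denominators are unchanged.
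\end{proof}

\begin{lem}\label{lem:square}
The number $\lambda_0$ is not a square in $F$. If $s_1,s_2$ are non-trivial $n$th roots of unity with $s_0s_1s_2=1$ and $\lambda_0\lambda_1\lambda_2$ is a square in $F$, then $2$ divides $1+\tau(s_0)+\tau(s_1)+\tau(s_2)$.
\end{lem}

\begin{proof}
For a non-trivial $n$th root of unity $s$, both $1+s$ and $1+\tau(s)$ are units at the primes over $2$. So the discriminants in Lemma~\ref{lem:roots} are units there, and $F$ is unramified at $2$. Complete at any such prime and let $\mathrm{Fr}$ be the Frobenius. The map $\delta(v)=(v^2-\mathrm{Fr}\,v)/2v^2\bmod2$ is a homomorphism from the units to the additive group of the residue field, so it kills squares.

Put $\tau_i=\tau(s_i)$. Since $\lambda_i(3-\tau_i)=(1+\lambda_i)^2$ and $\mathrm{Fr}\,\tau_i=\tau_i^2-2$, we get $\delta(\lambda_i)=\tau_i/(1+\tau_i)\neq0$. Let $\sigma=\tau_0+\tau_1+\tau_2$. Using $\tau_0\tau_1\tau_2=\sum\tau_i^2-4$, we find
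\[
\delta(\lambda_0\lambda_1\lambda_2)=\frac{\sigma(1+\sigma)}{\prod(1+\tau_i)}.
\]
Finally, $\sigma\equiv\prod(1+s_i)$ is a unit.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:choice}]
If $n=p\geq11$, take $(s_1,s_2,s_3)=(s_0^2,s_0^{-3},s_0^5)$. Then (1) is clear, the second half of (3) is vacuous, and (2) and the rest of (3) follow from Lemma~\ref{lem:modp}. A sum of seven distinct $p$th roots of unity is not divisible by $2$, so Lemma~\ref{lem:square} gives (4).

Now let $n$ be composite. A primitive $n$th root of unity $s$ has $r=\phi(n)/(p-1)\geq5$ conjugates over $\Q(s_0)$, no two of which are inverse to each other. They remain conjugate over $\Q(s_0,\lambda_0)$, because by Lemma~\ref{lem:roots} the number $\lambda_0$ lies in no cyclotomic field. The function $\alpha$ is defined over $\Q(s_0,\lambda_0)$, and its zero set is invariant under inverting either coordinate. So a zero over $s$ would produce $4r\geq20$ zeros. But $\alpha$ also vanishes over $s=-1$. Indeed, there $\Lambda=-1$, and the denominators are non-real since $\lambda\neq\pm1$ is real and $\lambda_0$ is non-real of modulus one. This contradicts Lemma~\ref{lem:degree}, so (2) holds for all primitive roots.

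Condition (4) is also automatic. Otherwise Lemma~\ref{lem:square} would give a non-trivial quadratic equation modulo a prime over $2$, satisfied by all $r$ conjugates of $s_1$. This is impossible, since they remain distinct modulo that prime.

Form a graph on the primitive $n$th roots of unity by joining $s$ to $s_0s$. Call this edge \emph{active} if $\beta(s,(s_0s)^{-1})\neq0$; the obstruction is defined by Lemma~\ref{lem:roots}. The graph consists of cycles of length $p$ if $p^2\mid n$, and of $r$ paths with $p-1$ vertices otherwise. In the first case it has $\phi(n)\geq20$ edges. In the second case $r\geq6$, and it has $(p-2)r\geq18$ edges. By Lemma~\ref{lem:degree}, some edge is active.

We want an active edge, together with a third vertex in the same component that is joined to neither end by an active edge. In a cycle, or in a path with at least six vertices, take any active edge and a vertex adjacent to neither end. In a path with four vertices, take an active outer edge and the far endpoint if there is such an edge. Otherwise take the middle edge and either endpoint. Write the chosen edge as $\{s_1,s_0s_1\}$, put $s_2=(s_0s_1)^{-1}$, and let $s_3$ be the third vertex. Since $s_1^2\notin\langle s_0\rangle$, conditions (1) and (3) hold.
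\end{proof}

\end{document}
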